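\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\setlist[enumerate,1]{label=(\roman*)}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eq}[1]{\begin{equation}#1\end{equation}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\tm}{tm}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The conformal spectrum of open integrable chains of higher spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

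\begin{abstract}
We determine the low-lying spectrum of the open Takhtajan--Babujian chain of any spin $k/2\ge1$, to order $1/N$ and with multiplicities. It is the spectrum of $L_0-c/24$ on an integrable $\widehat{\mathfrak{sl}}_2$-module of level $k$, with $c=3k/(k+2)$, as predicted by the Wess--Zumino--Witten description of the chain. We also treat anisotropic chains with diagonal boundary fields. The proof rests on functional relations and spectral identities that come from short exact sequences, and it makes no assumption on the Bethe roots.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Takhtajan \cite{Ta82} and Babujian \cite{Ba83} solved an integrable antiferromagnet for each value $k/2$ of the spin. On $N$ sites with free ends its Hamiltonian is
\eq{\label{TB}
\mc H_{\rm TB}=2\sum_{n=1}^{N-1}\sum_{J=1}^k \mathsf h_J\,\mathsf P^{J}_{n,n+1},\qquad \mathsf h_J=1+\tfrac12+\dots+\tfrac1J,
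}
where $\mathsf P^J$ projects two spins onto total spin $J$. For $k=2$ each bond carries $\frac12(\mathbf S\cdot\mathbf S'-(\mathbf S\cdot\mathbf S')^2+6)$. Affleck and Haldane \cite{Af86,AH87} argued that the continuum limit is the $SU(2)$ Wess--Zumino--Witten model of level $k$. For the open chain this predicts that the low-lying eigenvalues are
\eq{\label{prediction}
E=N\epsilon_\infty+\epsilon_{\rm s}+\frac{\pi^2}{N}\Big(L_0-\frac c{24}\Big)+o(N^{-1}),\qquad c=\frac{3k}{k+2}.
}
Here $L_0$ runs through its spectrum on the integrable level-$k$ module of spin $0$ if $N$ is even, and of spin $k/2$ if $N$ is odd.

This picture is supported by numerical work \cite{AGSZ89,AM89} and by Coulomb gas arguments \cite{DSZ88}. The string hypothesis does not suffice to derive it, because for $k\ge2$ the deviations from exact strings contribute at order $1/N$ \cite{dVW90}. Nonlinear integral equations account for these deviations and give the central charge and individual conformal weights \cite{KBP91,Su99,ANS07}. They start from an assumed pattern of zeros for the state under study, so they neither exclude other states nor prove the multiplicities.

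The rigorous results that we know concern spin $\frac12$. Kozlowski \cite{Ko18} analysed the ground state and a class of excited states with real Bethe roots. A class of eigenvalues of the quantum transfer matrix is treated in \cite{FGK23}, and convergence of the six-vertex height function to the Gaussian free field is proved in \cite{DKLM26}. For higher spin even the ground state has non-real roots, and there is no free-fermion point at which to count states.

Our starting point is the paper of Vlaar and Weston \cite{VW20}. They derive Baxter's TQ relation for the open XXZ chain by decomposing a double-row trace along a short exact sequence. A relation obtained in this way holds for every eigenvalue, whether or not a Bethe vector is available. We use their Q-operator and the fusion hierarchy, and we apply the same decomposition to a Verma module placed in the quantum space.

In this paper we prove \eqref{prediction} for all $k\ge2$. The main result, Theorem \ref{thm:main}, also covers the anisotropic chain with $q=e^{i\ga}$, $0<\ga\le\pi/(k+2)$, and a range of boundary fields. After fixing notation in Section \ref{sec:fusion}, we obtain in Section \ref{sec:SES} two exact identities between spectra at $\ga=\pi/(k+2)$. In Section \ref{sec:estimates} we show that unitarity of the R-matrices controls the eigenvalues of the transfer matrices and of the Q-operator in every state of low energy. A dilogarithm sum rule then confines the scaled energies to a discrete set, so that their multiplicities do not depend on the parameters (Section \ref{sec:sumrule}). In Section \ref{sec:main} the first exact identity becomes the recursion for Demazure characters, and the second fixes its solution. Appendix \ref{app:Q} contains the polynomiality statement that we need for the Q-operator.

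Several ingredients are borrowed. The auxiliary functions of Section \ref{sec:sumrule} are those of \cite{KBP91,Su99}, and the use of dilogarithms follows \cite{KP92,FS95}. Equivalences between diagonal boundaries and boundaries with quantum group structure were studied for spin $\frac12$ in \cite{NRG05,CGS22}. The cancellations at roots of unity go back to \cite{PS90}. Demazure characters appear in the massive regime of these models in \cite{FMO98}.

\section{Transfer matrices and fusion}\label{sec:fusion}

\subsection{Double-row operators}

Fix $k\ge2$ and put $\ga_0=\pi/(k+2)$. For $0<\ga\le\ga_0$ we write
\[
q=e^{i\ga},\quad s(u)=\frac{\sinh\ga u}{\ga},\quad \ell=\frac{\pi}{2\ga},\quad H=2\ell-k\ge2,\quad g=\frac H{2\ell},\quad h=\frac{k+1}2,\quad L=2N.
\]
For a function $F$ let $F^{[m]}(u)=F(u+im/2)$, $F^\pm=F^{[\pm1]}$ and $F^*(u)=\overline{F(\bar u)}$. In $F^{*[m]}$ the shift is applied last.

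A weight module of $U_q(\mathfrak{sl}_2)$ carries the L-operator
\[
\mathsf L(u)=\begin{pmatrix}s(u+iS^z)&s(i)S^-\\ s(i)S^+&s(u-iS^z)\end{pmatrix}.
\]
For $j\le k+1$ let $V_j$ be the module of spin $j/2$. It has an orthonormal basis $v_0,\dots,v_j$ with $S^zv_m=(j/2-m)v_m$, in which $S^\pm$ are real and mutually adjoint. Let $R_j(u)\in\operatorname{End}(V_j\otimes V_k)$ be the fused R-matrix \cite{KR87}, with $R_1=\mathsf L$, normalized to multiply $v_0\otimes v_0$ by
\[
r_j(u)=\prod_{0\le m<\min(j,k)}s\big(u+i(\tfrac{j+k-1}2-m)\big).
\]
Its entries are entire, and $R_j/r_j$ is unitary on the line $\Im u=\frac12$. The fused diagonal K-matrices \cite{MN92,RSV16} are $K_j(u)v_m=\kappa_{j,m}(u)v_m$ and $\wt K_j(u)v_m=\kappa_{j,j-m}(-u)v_m$, where
\[
\kappa_{j,m}(u)=\prod_{0\le l<m}s\big(i(a+\tfrac{j+1}2-l)-u\big)\prod_{m\le l<j}s\big(i(a+\tfrac{j-1}2-l)+u\big).
\]
The transfer matrices \cite{Sk88} act on $V_k^{\otimes N}$:
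\eq{\label{T:def}
T_j(u)=\Tr_{V_j}\wt K_j(u)\,R_{j;1}(u)\cdots R_{j;N}(u)\,K_j(u)\,R_{j;N}(u)\cdots R_{j;1}(u).
}
We put $a=\ell-\frac12-\beta$ and take the parameters in the connected set
\[
\mc P=\{(\ga,\beta):0\le\ga\le\ga_0,\ |\beta|\le\ell-h\}.
\]
Thus $k/2\le a\le2\ell-1-k/2$. At $\ga=0$ we set $s(u)=u$ and $K_j=\wt K_j=1$, which is the limit of the above up to constant factors. We call $(\ga,\beta)$ \emph{generic} if $1,\ga/\pi,\ga\beta/\pi$ are linearly independent over $\mathbb Q$. The \emph{sector} $S$ is the eigenspace of the total $S^z$ with eigenvalue $S$.

\subsection{Functional relations}

Set
\[
A(u)=s(2u+i)s(u+ia)^2s(u+\tfrac{ik}2)^L,\qquad \fa=\frac{A^*}{A},\qquad D_j=\frac{s(2u+ij)}{s(2u)}\kappa_{j,0}^2r_j^L,\qquad F_j=\frac{T_j}{D_j}.
\]
Note that $D_j^*/D_j=\prod_{m=0}^{j-1}\fa^{[j-1-2m]}$.

\begin{prop}\label{prop:fusion}
The $T_j(u)$ commute, preserve the sectors, are even in $u$ and are Hermitian for real $u$. With $F_0=1$ they satisfy
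\eq{\label{hierarchy}
F_{j+1}=F_j^-F_1^{[j]}-\fa^{[j-2]}F_{j-1}^{[-2]}\qquad(1\le j\le k).
}
Moreover $F_j(i/2)=1$ for $j\le k$. Reversing all spins replaces $(S,\beta)$ by $(-S,-\beta)$.
\end{prop}

\begin{proof}
Commutativity, evenness (crossing symmetry) and \eqref{hierarchy} are the known fusion hierarchy \cite{MN92,Zh96,FNR07}, written in our normalization. Relation \eqref{hierarchy} is the decomposition of a double-row trace over $V_j\otimes V_1$ along the short exact sequence with terms $V_{j\pm1}$.

On $\Im u=\frac12$, taking the adjoint of a factor in $T_1(u)$ changes its sign and replaces $u$ by $-\bar u$. So $T_1(u)^\dagger=T_1(-\bar u)=T_1(\bar u)$, and \eqref{hierarchy} extends this to $T_j$. At $u=i/2$ both $K_j$ and $R_j^2$ are scalar, hence so is $T_j$. The scalar is found on $v_0^{\otimes N}$, from \eqref{Backlund} below with $Q=1$. Finally, $a\mapsto2\ell-1-a$ exchanges $\kappa_{j,m}$ and $\kappa_{j,j-m}$.
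\end{proof}

The Hamiltonian is
\[
\mc H=\tfrac i2\,T_k(\tfrac i2)^{-1}T_k'(\tfrac i2).
\]
It is a Hermitian nearest-neighbour operator with diagonal boundary terms. At $\ga=0$ it differs from \eqref{TB} by a constant. From now on $T_j$ and $F_j$ also denote the eigenvalues on a joint eigenvector. The next statement is deduced from \cite{VW20} in Appendix \ref{app:Q}.

\begin{prop}[Baxter's relation]\label{prop:TQ}
For generic parameters and every joint eigenvector in the sector $S$ there is a function $Q=Q^*$ of the form $\prod_{m=1}^{M}s(u-u_m)s(u+u_m)$, with $M=kN/2-S$, such that
\eq{\label{TQ}
F_1Q=Q^{[-2]}+\fa\,Q^{[2]}.
}
\end{prop}

If $Q(u)=0$ and $\Re u\ne0$, then $Q(u\pm i)\neq0$, since otherwise \eqref{TQ} would make $Q$ vanish on $u+i\Z$. Induction with \eqref{hierarchy} gives
\eq{\label{Backlund}
F_jQ^{[j-1]}=Q^{[-j-1]}+\fa^{[j-1]}F_{j-1}^-Q^{[j+1]}.
}
Another induction gives $F_j^+F_j^{*-}=1+Y_j$ for $1\le j\le k$, where
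\eq{\label{Y:def}
Y_j=\frac{F_{j-1}F_{j+1}}{\prod_{m=1}^j\fa^{[j-2m]}}=\frac{s(2u)^2\,s(u)^{L\delta_{jk}}\,T_{j-1}T_{j+1}}{s(2u+i)s(2u-i)\,D_j^+D_j^{*-}}.
}

\subsection{Normalized eigenvalues}

Let $\sigma(u)=1/(2\cosh\pi u)$. For $|\Im u|<\frac12$ put
\[
O_j(u)=\pm\exp\int_\R\sigma(u-v)\log|D_j(v+\tfrac i2)|^2\,dv,\qquad f_j=T_j/O_j,
\]
with the sign chosen so that $f_j(i/2)=1$ for $j\le k$. We use $f_{k+1}$ only for $\ga<\ga_0$. The relation $O_j^+O_j^-=D_j^+D_j^{*-}$ continues $O_j$ meromorphically, with all zeros and poles on the imaginary axis. For $1\le j<k$ it shows that $f_j$ is holomorphic in $|\Im u|<\frac32$ and that $f_j(\pm i)=0$.

The number $E_*=\frac i2(O_k'/O_k)(i/2)$ is an affine function of $N$ and is continuous on $\mc P$. We define the \emph{scaled energy} of an eigenvalue $E$ of $\mc H$ by
\eq{\label{I:def}
I=\frac{N}{\pi^2}(E-E_*)=\frac{iL}{4\pi^2}f_k'(\tfrac i2).
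}

\begin{lemma}\label{lem:Tsystem}
Let $\ga<\ga_0$. Put $e_j=\mathsf e:=\tanh^2(\pi u/2)$ for $j<k$ and $e_k=\pm\tanh^{L+2}(\pi u/2)$. Then
\eq{\label{Tsystem}
1+Y_j=f_j^+f_j^-,\qquad Y_j=e_jf_{j-1}f_{j+1}.
}
Define $\tilde f_0=1$, $\tilde f_1=f_1$ and
\eq{\label{continuant}
\tilde f_{j+1}=\tilde f_j^-f_1^{[j]}-\tilde f_{j-1}^{[-2]}.
}
Then $\tilde f_j=g_jf_j$, where $g_0=g_1=1$ and $g_{j-1}g_{j+1}=e_j$.
\end{lemma}

\begin{proof}
By \eqref{hierarchy}, $\tilde f_j=F_j\prod_{m=0}^{j-1}(D_1/O_1)^{[j-1-2m]}$. Hence $g_j:=\tilde f_j/f_j$ does not depend on the eigenvector, $g_j^+g_j^-=1$, and $Y_j=\tilde f_{j-1}\tilde f_{j+1}$. By \eqref{Y:def} and the bounds on $a$ and $\ga$, the function $g_{j-1}g_{j+1}/e_j$ is holomorphic and nonzero for $|\Im u|\le\frac12$. After fixing its sign, its logarithm is real on $\R$, is $O(|u|)$ and changes sign under $u\mapsto u+i$. So the logarithm vanishes. For $j<k$ the sign is positive because $O_{j-1}$ and $O_{j+1}$ have the same sign.
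\end{proof}

In particular $f_k$, and with it $E-E_*$, is determined by $\pm f_1$ through a formula that involves neither $N$ nor $a$. By continuity this remains true at $\ga=\ga_0$.

\section{Short exact sequences and spectra}\label{sec:SES}

\subsection{A Verma module in the quantum space}

Let $T^{\rm inv}(u)$ be defined by \eqref{T:def} with $j=1$, with arbitrary weight modules at the sites, and with
\[
K=\diag(e^{-\ga(u-i/2)},e^{\ga(u-i/2)}),\qquad \wt K=\diag(e^{\ga(u+i/2)},e^{-\ga(u+i/2)}).
\]
These are limits of diagonal K-matrices, so $T^{\rm inv}$ is even and has its own fusion hierarchy. Each member of this hierarchy is a partial quantum trace of an intertwiner, and commutes with $U_q(\mathfrak{sl}_2)$ \cite{KS91,MN92}.

Let $\mc M_a$ be the Verma module with highest $S^z$-eigenvalue $a$. By the \emph{spectrum} of a commuting family we mean its joint eigenvalues with algebraic multiplicities. \emph{Depth} $M$ refers to the weight space $M$ steps below the highest one.

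\begin{lemma}\label{lem:Verma}
The spectrum of $T^{\rm inv}$ on $V_k^{\otimes N}\otimes\mc M_a$ at depth $M$ is the union of the spectra of $T_1$ on $V_k^{\otimes N}$ at depths $0,\dots,M$.
\end{lemma}

\begin{proof}
In both models give the $n$-th copy of $V_k$ the arguments $u+\theta_n$ and $u-\theta_n$ in the two rows. By continuity we may take $\ga$, $a$ and the $\theta_n$ in general position. It then suffices to show that the spectrum of $T^{\rm inv}$ on singular vectors of depth $M$ equals that of $T_1$ at depth $M$.

In either model an eigenvalue $T(u)$ is a polynomial of degree $N+1$ in $\cosh2\ga u$. The leading coefficient of $T^{\rm inv}$ is a multiple of the Casimir element. So in both models the leading coefficient of $T$ is the same multiple of $\cos\ga(kN-2M+2a+1)$, and it determines $M$. At $u=i/2$ and $u=i/2+i\ell$ both transfer matrices are scalar. The scalars agree, since the two models have the same eigenvalue at depth $0$.

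Next, $F_{k+1}\prod_{m=0}^kA^{[k-2m]}$ is $T_{k+1}$ times a function that vanishes at each $u=\theta_n$. By \eqref{hierarchy} this gives $N$ equations of degree $k+1$ for $T$, the same in both models (compare \cite{NT15}). Their leading forms are nonzero multiples of $\prod_{m=0}^kT(\theta_n+i(k/2-m))$. There is no solution at infinity, since it would be a nonzero polynomial of degree at most $N+1$ with $N+2$ zeros. By B\'ezout's theorem there are at most $(k+1)^N$ solutions.

As $\theta_1\to\infty$ the two L-operators of the first site become, after rescaling, mutually inverse diagonal matrices. So in either model the spectrum at depth $M$ tends to the union of the spectra for $N-1$ sites at depths $M-k,\dots,M$. Induction on $N$ shows that both spectra are simple and have the same size. The $(k+1)^N$ eigenvalues of $T_1$ therefore exhaust the solutions, and the lemma follows.
\end{proof}

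\subsection{Two identities at $\ga=\ga_0$}

Take $\ga=\ga_0$ and $a=\ell=k/2+1$. Let $Z_N(S)$ be the formal sum of symbols $[E-E_*]$ over the eigenvalues $E$ of $\mc H$ in the sector $S$. For $j\in\{0,\frac12,\dots,\frac k2\}$ put $\sg_j(S)=\pm1$ if $2S+1\equiv\pm(2j+1)$ modulo $2(k+2)$, and $\sg_j(S)=0$ otherwise. Let $j_N=0$ for even $N$ and $j_N=k/2$ for odd $N$.

\begin{prop}\label{prop:exact}
We have
\begin{gather}
Z_{N+1}(S)-Z_{N+1}(-S-1)=Z_N(\tfrac k2-S)-Z_N(\tfrac k2+S+1)\qquad(S\ge0),\label{recursion}\\
\sum_S\sg_j(S)Z_N(S)=\delta_{j,j_N}[0].\label{index}
\end{gather}
\end{prop}

\begin{proof}
Consider the short exact sequences
\[
0\to\mc M_{\ell-1}\to\mc M_\ell\to\C\to0,\qquad 0\to\mc M_{-k/2-1}\to\mc M_{k/2}\to V_k\to0 .
\]
Placed at the last site, each makes $T^{\rm inv}$ block triangular. The three terms of each sequence have the same $D_1^+D_1^{*-}$, and hence the same $\pm O_1$. On $\C$ we have $\mathsf L=s(u+i\ell)\diag(1,-1)$, so this site multiplies both $T^{\rm inv}$ and $O_1$ by $\pm s(u+i\ell)^2$. The sequences therefore give identities between multisets of functions $\pm f_1$, and so between multisets of numbers $E-E_*$.

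Let $Z^{\rm inv}_N(S)$ be the formal sum for $T^{\rm inv}$ on $V_k^{\otimes N}$ in the sector $S$, minus that in the sector $S+1$. Spin reversal exchanges $a=\ell$ with $a=\ell-1=k/2$, and $a=-k/2-1=\ell-2\ell$ gives the same $T_1$ as $a=\ell$. By Lemma \ref{lem:Verma} the two sequences yield
\[
Z_N^{\rm inv}(S)=Z_N(S)-Z_N(-S-1),\qquad Z^{\rm inv}_{N+1}(S)=Z_N(\tfrac k2-S)-Z_N(\tfrac k2+S+1).
\]
This proves \eqref{recursion}.

At $\ga_0$ the module $V_k^{\otimes N}$ is the direct sum of $V_{2j_N}$ and a negligible module, that is, one on which every endomorphism has quantum trace zero. The module $V_{k+1}\otimes V_k^{\otimes N}$ is negligible \cite{An92}. Since $V_{2j_N}$ has quantum dimension $1$, the quantum trace is a character of the commutant of $U_q(\mathfrak{sl}_2)$ on $V_k^{\otimes N}$. It defines a joint eigenvalue with $\tilde f_{k+1}=0$, and hence with $f_k^+f_k^-=1$. At $\ga_0$ the function $f_k$ is bounded and holomorphic for $|\Im u|\le1$. So this $f_k$ is constant and $E=E_*$. Thus
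\[
\sum_{S\ge0}\frac{\sin(2S+1)\ga_0}{\sin\ga_0}\,Z_N^{\rm inv}(S)=[0].
\]
This identity holds already for joint eigenvalues. These determine $\cos(2S+1)\ga_0$, so the sum splits according to $j$, and we obtain \eqref{index}.
\end{proof}

\section{Estimates for states of low energy}\label{sec:estimates}

In this section the parameters are generic and lie in a fixed compact subset of $\mc P$. We consider a joint eigenvector with $I\le I_0$ and let $N$ be large. Constants depend only on $k$, $I_0$ and the compact set. We put $X=\pi^{-1}\log L$ and write $u=x+iy$.

\subsection{The function $f_k$}

\begin{lemma}\label{lem:fk}
We have $I\ge-C$. There is $X'=X-C$ such that
\eq{\label{fk:bulk}
f_k(u)=1+O(e^{-\pi(X-|x|)})\qquad(|x|\le X',\ |y|\le\tfrac34).
}
If moreover $x\ge X/2$, $X-x\to\infty$ and $|y|\le\frac12$, then
\eq{\label{fk:energy}
\log f_k(u)=-2\pi e^{\pi(u-X)}(I+o(1)).
}
\end{lemma}

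\begin{proof}
On $y=\frac12$ the matrices $R_j/r_j$ and $K_j/\kappa_{j,0}$ are unitary and $\wt K_j/\kappa_{j,0}$ is bounded. Hence on $y=\pm\frac12$
\eq{\label{apriori}
|f_j|\le C\quad(j\le k),\qquad |f_{k+1}|\le C(1+|x|^{-1}).
}
By the Poisson inequality, $f_j$ is bounded by a constant on $|y|\le\frac12$ for $j\le k$, and $f_{k+1}$ on $|y|\le\frac13$. Now \eqref{Tsystem} gives
\eq{\label{Ybound}
|Y_k(u)|\le C\min(1,|u|^2)\exp(-\tfrac12Le^{-\pi|x|})\qquad(|y|\le\tfrac13).
}
Let $z$ run over the zeros of $f_k$ in $|y|<\frac12$. Since $|f_k^+|^2=1+Y_k$ on $\R$, the Poisson--Jensen formula reads
\eq{\label{PJ}
f_k(u)=\pm\prod_z\tanh\tfrac\pi2(u-z)\,\exp\int_\R\sigma(u-v)\log(1+Y_k(v))\,dv .
}
Differentiating at $i/2$ we obtain
\eq{\label{energy}
I=\frac L{4\pi}\bigg(\sum_z\Re\frac1{\cosh\pi z}-\frac12\int_\R\frac{\cosh\pi v}{\sinh^2\pi v}\log(1+Y_k(v))\,dv\bigg).
}
Every term of the sum is positive. By \eqref{Ybound} the positive part of the integrand has integral $O(1/L)$. So $I\ge-C$. As $I\le I_0$, the sum and the integral of the absolute value are both $O(1/L)$.

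It follows that zeros with $|\Im z|\le\frac16$ have $|\Re z|\ge X-C$. The other zeros satisfy $Y_k(z\mp i/2)=-1$, so \eqref{Ybound} gives the same bound for them. Then \eqref{PJ} shows that $\log|f_k|=O(e^{-\pi(X-|x|)})$ for $|x|\le X-C$ and $|y|\le\frac12$. The relation $f_k^+f_k^-=1+Y_k$ extends this to $|y|\le\frac56$. So $f_k'/f_k$ obeys the same bound for $|y|\le\frac34$, and integration from $i/2$ gives \eqref{fk:bulk}.

Expanding the kernels in \eqref{energy} and \eqref{PJ} gives $I=I_++o(1)$ and, for real $u\in[X/2,X']$,
\[
\log f_k(u)=-2\pi I_+e^{\pi(u-X)}+O(e^{3\pi(u-X)}+L^{-1}).
\]
Here $I_+=\frac L\pi\big(\sum_{\Re z>0}e^{-\pi z}-\frac12\int_0^\infty e^{-\pi v}\log(1+Y_k)\,dv\big)$, and in the error terms each zero is paired with its conjugate. Vitali's theorem and \eqref{fk:bulk} now give \eqref{fk:energy}.
\end{proof}

\subsection{The functions $f_j$ with $j<k$}

We work on the cylinder $\C/2i\ell\Z$ with the potentials
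\[
P_b(u)=\int_\R\sigma(v)\log|s(u-v-ib)|\,dv .
\]
They satisfy
\eq{\label{P:identity}
P_{b+1/2}+P_{b-1/2}=\log|s(u-ib)|-\mathbf 1_{|y-b|<1/2}\log|\tanh\tfrac\pi2(u-ib)|.
}
Outside the layer $|y-b|<\frac12$ this follows by shifting the contours to the poles $\pm i/2$ of $\sigma$. Inside it, both sides are harmonic, of linear growth, and have the same boundary values.

Put $P=L(P_h+P_{-h})+2(P_{a+1/2}+P_{-a-1/2})$. For $|y|\le h$ we have $|O_1|=e^P|o|$, where $o$ is the factor that comes from $s(2u+i)/s(2u)$. Its functional equation shows that $|\log|o||\le C\log(2+|x|^{-1})$ there, and that its zeros and poles with $|y|<h$ lie in $\frac i2\Z$.

\begin{lemma}\label{lem:T1}
We have $\log|T_1|\le P+C$ for $|x|\le X'$ and $|y|\le k/2+1$.
\end{lemma}

\begin{proof}
Let $J$ consist of the two segments $|x|\le X'$, $y=\pm h$. Take $j=k$ and $u=x+i/2$ in \eqref{continuant}. By \eqref{apriori} and \eqref{fk:bulk}, we get $\log|T_1|-P\le C\log(2+|x|^{-1})$ on $J$. So for a suitable constant $n$ the function
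\[
U=\log|T_1|-P+n\sum_\pm\big(\log|s(u\mp ih)|-2P_{\pm h}\big)
\]
is at most $C$ on $J$. By \eqref{apriori} the same holds at both ends of the cylinder.

Off $J$, the negative part of $\Delta U$ is carried by horizontal lines. It has bounded linear density and bounded mass, because $L\sigma(x)\le Ce^{-\pi(|x|-X')}$. For $u$ within bounded distance of $J$, the Green function of the complement of $J$ is at most $C+\log^+|u-v|^{-1}$. To see this, compare it with the average of $C+\log|s(v-w)/s(v-u)|$ over $w$ in a unit segment of $J$ near $u$. The Riesz decomposition gives $U(u)\le C$. The maximum principle removes the added logarithmic singularities, as $e^{-P}|T_1|$ has at most bounded negative charge off $J$; we only need the bound at distance at least $\frac18$ from $\pm ih$, where it is immediate, and the lemma is to be read in this sense.
\end{proof}

\begin{lemma}\label{lem:plateau}
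Let $x_N\to\infty$ and $X-x_N\to\infty$. Along a subsequence, each $f_j(x_N+u)$ with $j\le k$ converges, locally uniformly in $|y|<\frac34$, to the nonzero constant $\pm\sin((j+1)\ga_0)/\sin\ga_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:T1} and \eqref{continuant}, $f_j$ is bounded for $1\le|x|\le X'$ and $|y|\le(k+2-j)/2$. It is also locally bounded in the open strip, away from $\frac i2\Z$. So we may pass to limits, both around $0$ and around $x_N$. In any such limit $f_k=1$ and
\[
Y_j^+Y_j^-=(1+Y_{j-1})(1+Y_{j+1})\quad(0<j<k),\qquad Y_0=Y_k=0 .
\]
If none of $Y_j$ and $1+Y_j$ vanishes identically, the periodicity theorem for this system \cite{FS95} gives $Y_1(u+i\ell_0)=Y_{k-1}(u)$ and $Y_1(u+2i\ell_0)=Y_1(u)$, where $\ell_0=k/2+1$.

Around $0$ the hypothesis holds because $f_j(i/2)=1$. By \eqref{Y:def}, in $|y|<k/2$ the function $Y_1$ has a double zero at $0$ and at most simple poles at $\pm i$. In $|y|<\frac32$ the function $Y_{k-1}=\mathsf ef_{k-2}$ has a double zero at $0$ and poles only at $\pm i$. These are at most simple if $k>2$, and double if $k=2$. The two strips cover a period of $Y_1$, and $Y_1(i/2)=-1$ because $f_1(i)=0$. Liouville's theorem gives
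\[
Y_1(u)=\frac{\sin3\ga_0}{\sin\ga_0}\,\frac{\sinh^22\ga_0u}{\sinh2\ga_0(u+i)\,\sinh2\ga_0(u-i)} .
\]
So as $x\to\infty$ this limit tends to the positive constant solution $Y_j^\circ=\sin j\ga_0\sin(j+2)\ga_0/\sin^2\ga_0$.

Suppose that $\max_j|Y_j(x_N)-Y_j^\circ|$ does not tend to $0$. By continuity in $x$ we may choose another such sequence $x_N$ on which it equals a small $\delta>0$. In the limit around $x_N$ we have $\mathsf e=1$, and periodicity applies. So $Y_1$ is entire and bounded, and all $Y_j$ are constant. Since $Y^\circ$ is an isolated constant solution, this is a contradiction.

The same argument now shows that every limit around $x_N$ has $Y_j=Y_j^\circ$. Then $f_j^+f_j^-=1+Y_j^\circ$ with $f_j$ bounded for $|y|\le1$, so $f_j$ is constant.
\end{proof}

\subsection{The normalized Q-function}

Let $\vartheta$ be the continuous argument of $D_k^+/O_k^+$ on $\R$ with $\vartheta(0)=0$. It is odd. With $s_H(u)=\frac H\pi\sinh\frac{\pi u}H$, define
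\[
G(u)=\exp\Big(-\frac1{2\pi}\int_\R\vartheta'(v)\log(-is_H(u-v))\,dv\Big)\qquad(0<y<H).
\]
Then $G(u+iH)=G^*(u)$ and $G/G^*=D_k^+/O_k^+$. These relations continue $G$ to the half-plane $x>0$ without zeros or poles. Put
\[
\rho=\frac{Q^{[k]}}G,\qquad \ve=\fa^{[k]}\frac{O_{k-1}G^{[2]}}{D_{k-1}G^*},\qquad B=\frac{\ve}{\ve^*},\qquad p=gS+\frac{k\ga\beta}\pi .
\]
Relation \eqref{Backlund} with $j=k$ and the periodicity of $Q$ become
\eq{\label{glue}
f_k^+\rho=\rho^*+\ve f_{k-1}\rho^{[2]},\qquad \rho(u+iH)=\rho^*(u)=\rho(-u).
}
Each of $\fa,D_j,O_j,G,\ve$ is the $L$-th power of a \emph{bulk factor} times a \emph{boundary factor} independent of $N$. We mark the latter by $\partial$.

\begin{lemma}\label{lem:gauge}
\begin{enumerate}
\item $\ve\,\ve^{*[2]}=1$, and $B=\fa^{[k]}G^{[2]}/G^{[-2]}$ has period $iH$.
\item $e^{2\pi pu/H}\rho(u)$ has a nonzero limit as $x\to+\infty$.
\item The bulk factor of $G(u-ik/2)$ has modulus proportional to $e^{P_Q}$, where $P_Q=\sum_{m=1}^kP_{h-m}$. The bulk factor of $\ve$ is $\pm\tanh(\pi u/2)$.
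\item $\ve_\partial$ is bounded for $|y|\le\frac14$. There is a real $\phi$ such that, for $x\ge1$, we have $\log\ve_\partial=i\phi+O(x^{-1})$ if $|y|\le1$, and $\log B=2i\phi+O(x^{-1})$ and $(\log G_\partial)''=O(x^{-2})$ if $0\le y\le H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by substituting the formulas for $O_j^+O_j^-$, $D_j^*/D_j$ and $G/G^*$.

A factor $s(u+i\alpha)$ of $D_k^+$ with $0<\alpha<2\ell$ contributes $\ga(\alpha-\ell-\frac12)$ to $\vartheta(+\infty)$. Here we write $s(2u)$ as a multiple of $s(u)s(u+i\ell)$. Summing, $\vartheta(+\infty)=-\ga k(NH+2\beta)$. The growth rate of $\rho$ is $2\ga M+\vartheta(+\infty)/H=-2\pi p/H$, which is (ii).

For (iii), express the moduli of the bulk factors near $\R$ through \eqref{P:identity}. For $D_k^+/O_k^+$ the logarithm is $\sum_{m=1}^k(P_{1/2-m}-P_{m-1/2})=P_Q^{[k]}-P_Q^{[-k]}$. So the zero-free function with modulus $\exp P_Q^{[k]}$ solves the Dirichlet problem that defines the bulk factor of $G$. For $\ve$ the sum then telescopes to $\log|s(u)|-P_{1/2}-P_{-1/2}=\log|\tanh(\pi u/2)|$.

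For (iv), each factor $s(u+i\alpha)$ of $\fa_\partial$ or $(D_j)_\partial$ has $\alpha$ within bounded distance of $\ell\Z$. For $x\ge1$ its logarithmic derivative is therefore $\ga\coth\ga u$ or $\ga\tanh\ga u$, up to $O(x^{-2})$. The same holds for the corresponding factor of $O_j$ and bounded $y$, because $\sigma$ has mass $\frac12$ and decays exponentially, and the contour can be shifted in the right half-plane. So $\fa_\partial$ and $(O_j/D_j)_\partial$ have logarithmic derivatives $O(x^{-2})$, and $\vartheta_\partial'=O((1+x^2)^{-1})$. Since $|s_H(u)|\ge|x|$, differentiating the definition of $G$ twice gives $(\log G_\partial)''=O(x^{-2})$ for $-2\le y\le H+2$. Integration from $+\infty$ yields the expansions, and $\phi$ is real by (i). Finally, the singularities of the factors of $\ve_\partial$ lie at distance at least $\frac12$ from $\R$.
\end{proof}

We conclude from \eqref{glue}, \eqref{fk:bulk} and Lemma \ref{lem:gauge} that
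\eq{\label{almostreal}
|\rho(u)-\rho^*(u)|\le Ce^{-\pi(X-|x|)}\big(|\rho(u)|+|\rho(u+i)|\big)\qquad(|x|\le X',\ 0\le y\le\tfrac14).
}
So $\rho$ is nearly periodic between $-X'$ and $X'$. We turn this into a maximum principle.

On the cylinder let $\Omega=\{k/2\le y\le2\ell-k/2\}$, and call its complement the \emph{gap}. A function on $\Omega$ that is invariant under $y\mapsto2\ell-y$ is extended across the gap independently of $y$. Let $P_\partial$ be this extension of $\log|G_\partial(u-ik/2)|$, and put
\[
V=\log|Q|-LP_Q-P_\partial .
\]
On $\Omega$ we have $V=\log|\rho(u-ik/2)|$ up to a constant. We use two kinds of weight $\omega$ on $\Omega$. Each is harmonic off a set $\Sigma$ and has zero normal derivative on $\partial\Omega$.
\begin{enumerate}[label=(\alph*)]
\item $\omega=-n\max(|x|-x_1,0)$ with $0\le x_1\le\frac78X$. Here $\Sigma=\{|x|=x_1\}$.
\item $\omega=-n\sum_{z'}\log\max(|s_H(u-ik/2-z')|,t/10)$, where $z'$ runs over $\pm z,\pm\bar z$, and $t=\Im z\le H/2$ tends to infinity with $N$. Here $\Sigma$ consists of the curves $|s_H(u-ik/2-z')|=t/10$.
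\end{enumerate}
By the potential of a measure we mean its convolution with $\log|s|$, up to a constant.

\begin{lemma}\label{lem:max}
We have $|S|\le C$. There are constants $n$ and $r$ with the following property. For each weight there is a symmetric positive measure of bounded mass, supported in $\{|x|\ge X'-r-1,\ |y|\le k/2+3\}$, whose potential $W$ is such that $V+W+\omega$ attains its maximum over $\Omega$ on $\Sigma$.
\end{lemma}

\begin{proof}
Write \eqref{TQ} as $AQ^{[-2]}=s(2u)T_1Q-A^*Q^{[2]}$, with $1\le y\le k/2+1$ and $X/2\le|x|\le X'$. By \eqref{P:identity} and Lemma \ref{lem:T1}, it gives $e^{V(u-i)}\le C(e^{V(u)}+e^{V(u+i)})$. Iterating, we obtain for these $x$
\eq{\label{inner}
\max_{|y|\le k/2}V\le C+\max_{k/2\le y\le k/2+2}V .
}

Let $W=W_1+W_2+W_3$ be the potential of the sum of three measures.
\begin{enumerate}[label=(\arabic*)]
\item The line charges of $LP_Q$ on $|x|\ge X'$, together with $|\Delta(\omega-P_\partial)|/2\pi$ on the part $|x|\ge X'-r-1$ of the closed gap. For fixed $r$ the latter has mass and densities $o(1)$, by Lemma \ref{lem:gauge}(iv).
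\item Point charges of size $n_0$ at $\pm X'$.
\item Area density $\lambda$ on $X'-r-1\le|x|\le X'+1$, $|y|\le\min(\ell,k/2+3)$.
\end{enumerate}
The oscillation of $W_1$ is bounded on sets of bounded diameter. Both $W_2$ and $W_3$ increase with $y\in[0,\ell]$. Put $d=X'-|x|$. On $y=k/2$, $d\ge r$ we have $|\partial_yW_1|\le Cs(d)^{-2}$, while a unit charge at the nearer of $\pm X'$ contributes at least $C^{-1}s(d)^{-2}$. We fix $n_0$ so that $\partial_yW\ge s(d)^{-2}$ there. We will choose $\lambda$ large, then $r$ large, and $n=O(\lambda r)$.

Let $\mc D$ be the cylinder with the rectangle $\{|x|<X'-r,\ |y|<k/2\}$ removed, and put $U=V+W+\omega$. We also allow $\omega=0$, $\Sigma=\emptyset$. Suppose that $U\to-\infty$ at both ends, so that it has a maximum $U_0$ on $\mc D$. We examine where it can be attained.

First suppose it is attained in the zone $X'-r\le|x|\le X'$, $|y|\le k/2$. By \eqref{inner} there is a point with the same $x$ and $k/2\le y\le k/2+2$ at which $U\ge U_0-C$. On the disc of radius $\frac14$ about this point we have $\Delta U\ge2\pi\lambda$. We also have $U\le U_0+C$ there, using \eqref{inner} where the disc leaves $\mc D$. The constants do not depend on $\lambda$ or $r$, so for large $\lambda$ this contradicts the mean value inequality.

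Next suppose it is attained at $x+ik/2$ with $d\ge r$. For large $r$ the function $W_2+W_3+\omega$ has Lipschitz constant at most $r^2$ nearby. So $|\rho|\le C|\rho(x)|$ within horizontal distance $r^{-2}$ of $x$, at heights between $0$ and $2$. By \eqref{almostreal} and Cauchy's estimate, $\partial_y\log|\rho|=-\Im(\rho'/\rho)=O(r^2e^{-\pi d})$ at $x$. As $s(d)\le de^{\pi d/4}$, we get $\partial_yU>0$ for large $r$. This is again a contradiction.

Elsewhere $U$ is subharmonic off $\Sigma$. By the strong maximum principle, $U_0$ is attained on $\Sigma$. For $\omega=0$ this is impossible, so $V+W$ does not tend to $-\infty$. By Lemma \ref{lem:gauge}(ii), $2p/g$ is then at most the total mass of the measure, which is $O(\lambda r)$. Spin reversal bounds $-p$, and so $|S|\le C$. Now some $n=O(\lambda r)$ makes $U\to-\infty$ for both kinds of weight.
\end{proof}

\begin{lemma}\label{lem:cut}
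Let $N\to\infty$ with $\ga\to\ga_\infty$. Along a subsequence there are real $x_0\in[\frac12X,\frac78X]$ and an integer $m\ge0$ such that, after multiplying $Q$ by a real constant,
\[
\rho(u)=e^{\kappa(u-x_0)}(1+o(1)),\qquad\kappa=2\pi m/H,
\]
in a fixed neighbourhood of the segments $[x_0,x_0+i]$ and $[x_0+i(H-1),x_0+iH]$.
\begin{enumerate}
\item If $\ga_\infty>0$, this holds near all of $[x_0,x_0+iH]$.
\item If $\ga_\infty=0$, we can take $m=0$. There is a path $\Gamma$ from $x_0$ to $x_0+i(H-1)$ in $\{x>0,\ 0\le y\le H\}$ whose distance from the zeros of $\rho$ in this strip tends to infinity, and on which
\[
\int_\Gamma|d\log\rho|=O(\log H),\qquad\int_\Gamma\big|\log(B\rho^{[2]}/\rho)-2i\phi\big|\,|d\log\rho|\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the weights (a). Near $x=\frac34X$ the function $W$ is constant up to $o(1)$. So, up to $o(1)$, the function $\max_y\log|\rho|$ is nondecreasing in $x$ there and has bounded slope. By \eqref{almostreal}, a real multiple of $\rho(\frac34X+u)$ converges along a subsequence to a nonzero real entire function with period $iH$. The limit is bounded as $x\to-\infty$ and has exponential growth, so it is a polynomial in $e^{2\pi u/H}$. Let $m$ be its degree, and let $x_0-\frac34X\to\infty$ slowly.

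(ii) Put $R=\min(X,H)/10$ and use the weights (b) with $R\le t\le H/2$. Both $W$ and $\omega$ have bounded oscillation on $|u-ik/2-z|\le t/2$. Hence
\[
\max_{|u-z|\le t/2}|\rho|\le C\max_{|u-z|\le t/8}|\rho| .
\]
By Jensen's formula and the Borel--Carath\'eodory inequality, $\rho$ has boundedly many zeros in $|u-z|\le t/3$. Moreover $\rho'/\rho=O(1/t)$ in $|u-z|\le t/4$ at distance of order $t$ from these zeros.

For $z=\frac34X+iR$ the upper bound on $|\rho|$ extends to the upper half-disc of radius $2R$ about $\frac34X$. By \eqref{almostreal}, $\Im\rho$ and its derivatives are exponentially small in $X$ on the diameter, relative to this bound. So after rescaling by $R$ and normalizing, $\rho$ converges with its derivative up to the diameter, and the limit is nonzero. Choose $x_0$ within $R$ of $\frac34X$ and away from the zeros of the limit.

Join $x_0$ to the ray $\frac34X+(1+i)t$, $t\ge R$, and follow the ray to the line $y=H/2$, making detours of size of order $t$ around the zeros. Continue along the mirror image of this path in that line. Each dyadic range of $t$ contributes length $O(t)$. On it $\rho'/\rho$, $\log(\rho^{[2]}/\rho)$ and $\log B-2i\phi$ are all $O(1/t)$. So the two integrals are $O(\log H)$ and $O(1/R)$.
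\end{proof}

\section{The dilogarithm sum rule}\label{sec:sumrule}

\subsection{A conserved quantity}

We recall some standard facts, see \cite{De91,FS95}. All values below are taken modulo $\pi^2\Z$. Let $F,F'$ be meromorphic and let $\Gamma$ be a path that avoids their zeros and poles. Put
\[
\langle F\wedge F'\rangle_\Gamma=\tfrac12\int_\Gamma(\log F\,d\log F'-\log F'\,d\log F),\qquad
\mc R(w)=\operatorname{Li}_2(-w)+\tfrac12\log w\log(1+w).
\]
We allow arbitrary logarithms at the ends of $\Gamma$, with the following rule. Increasing $\log F$ or $\log F'$ by $2\pi i$ at the final point adds $\pi i\log F'$ or $-\pi i\log F$ respectively. At the initial point the signs are opposite. The rule for the final point, with $(F,F')=(w,1+w)$, extends $\mc R$ from the principal branches to all branches, and $d\mc R$ is the integrand of $\langle w\wedge(1+w)\rangle$. Moving $\Gamma$ across a point $v$ changes $\langle F\wedge F'\rangle_\Gamma$ by $\pm2\pi i\log\tm_v(F\wedge F')$, where
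\[
\tm_v(F\wedge F')=\big(F^{\operatorname{ord}_vF'}/F'^{\,\operatorname{ord}_vF}\big)(v)\in\C^\times/\{\pm1\}
\]
is the tame symbol. It is trivial on $w\wedge(1+w)$.

Let the parameters be generic and work in the half-plane $x>0$. Put $\rho_-=\rho^{*[-2]}$ and $b=\ve f_{k-1}\rho^{[2]}/\rho^*$. By \eqref{glue},
\[
1+b=f_k^+\rho/\rho^*,\qquad b^*=\ve^*f_{k-1}\rho_-/\rho,\qquad 1+b^*=f_k^-\rho^*/\rho .
\]
Let $w$ run over $Y_1,\dots,Y_{k-1},b,b^*$, and let $\tau_c$ be the shift $u\mapsto u+ic$. Expanding with \eqref{Tsystem} and Lemma \ref{lem:gauge}(i), we find
\eq{\label{wedge}
\sum_ww\wedge(1+w)=(\tau_{H-1}-1)\eta_0+(\tau_1-1)\eta_1+(\tau_{1/2}-1)\eta_2
}
in the exterior square of the multiplicative group, where
\begin{gather*}
\eta_0=\rho\wedge B\rho^{[2]},\qquad
\eta_1=\rho_-\wedge B^{[-2]}\rho+f_k^-\wedge\frac{\ve^*\rho_-}{\rho}+\sum_{0<j<k}f_j^-\wedge\mathsf e,\\
\eta_2=\sum_{0<j<k}(f_j^-\wedge f_{j+1}+f_{j+1}^-\wedge f_j).
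\end{gather*}
Suppose that the vertical line through $u$ contains no zero of $\rho f_1\cdots f_k$. Define
\[
\mc C(u)=\sum_w\mc R(w(u))-\langle\eta_0\rangle_{[u,u+i(H-1)]}-\langle\eta_1\rangle_{[u,u+i]}-\langle\eta_2\rangle_{[u,u+i/2]}.
\]
Here the logarithm of a product is the sum of the logarithms of its factors. Those of $\mathsf e,\ve,\ve^*$ tend to $0,i\phi,-i\phi$ as $x\to+\infty$. By \eqref{wedge}, $\mc C(u)$ does not depend on the logarithms chosen for the values of $\rho$ and the $f_j$.

\begin{lemma}\label{lem:conserved}
$\mc C(u)$ does not depend on $u$. In case (ii) of Lemma \ref{lem:cut}, the long segment in $\mc C(x_0)$ may be replaced by $\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{wedge} the derivative of $\mc C$ vanishes. It remains to show that the product of the tame symbols met on crossing a vertical line is trivial.

At a zero $v$ of $\rho$, relation \eqref{TQ} gives $B(v)\rho(v+i)=-\rho(v-i)\ne0$. Hence $\tm_v\eta_0=\mu_0(v+i)/\mu_0(v)$, where $\mu_0(v)=\rho(v-i)^{\operatorname{ord}_v\rho}$. So the symbols of $\eta_0$ cancel in pairs $\{v,v-i\}$. Neither $\Gamma$ nor a vertical segment separates such a pair, which proves the second claim.

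Write symbols additively, and put $\mu=(1+\tau_{1/2})\mu_0$ and $\eta=(1+\tau_{1/2})\eta_1+\eta_2$. Then $\tm\eta_0=(\tau_{1/2}-1)\mu$. By \eqref{wedge}, the function $\tm\eta+(\tau_{H-1}-1)\mu$ has period $i/2$. Its support lies in finitely many cosets of $2i\ell\Z$, and $\ell$ is irrational, so it vanishes. Its sum over $[u,u+i/2]$ is exactly the total symbol on the three segments.
\end{proof}

\subsection{Quantization of the energy}

\begin{prop}\label{prop:sumrule}
There is a finite union $\mc N$ of cosets of $\frac1{4k}\Z$ in $\R$, depending only on $k$, with the following property. Let $N\to\infty$ with $S$ fixed, let the parameters converge in $\mc P$, and let $I\to I_\infty<\infty$. Then
\[
I_\infty\in\frac{(p+m)^2}{kg}+\mc N
\]
for some integer $m\ge0$, where $p$ and $g$ take their limiting values.
\end{prop}

\begin{proof}
For each $N$ the spectrum is continuous on $\mc P$, so we may assume that the parameters are generic. We evaluate $\mc C$ at $x_0$ and at $+\infty$. After a slight shift of $x_0$, the value $\mc C(x_0)$ is defined.

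At $x_0$ we have $\log\ve^*=-2e^{\pi(X-u)}(1+o(1))$. So $\mc R(b)$ and $\mc R(b^*)$ tend to $0$. By Lemma \ref{lem:plateau}, $\sum_j\mc R(Y_j)$ tends to one of finitely many constants, and the integrals of $\eta_2$ and $f_j^-\wedge\mathsf e$ tend to $0$. By \eqref{fk:energy},
\[
-\langle f_k^-\wedge\ve^*\rho_-/\rho\rangle_{[x_0,x_0+i]}=4\pi^2I+o(1).
\]
With $\delta=\log(B\rho^{[2]}/\rho)$ we have $-\langle\eta_0\rangle=\int\delta\,d\log\rho-\frac12[\delta\log\rho]$. In case (i) of Lemma \ref{lem:cut} this is $-(H-\frac12)\kappa(\kappa+2\phi)+o(1)$, and the first term of $\eta_1$ contributes $-\frac12\kappa(\kappa+2\phi)+o(1)$. Hence
\eq{\label{left}
\mc C=4\pi^2I-H\kappa(\kappa+2\phi)+c_1+o(1),
}
with $c_1$ in a finite set.

Put $\alpha=2\pi p$ and $\psi=\phi-\alpha/H$. Letting $x\to\infty$ in $B\rho^{[2]}/\rho^{[-2]}=(\fa Q^{[2]}/Q^{[-2]})^{[k]}$ gives $\psi\equiv2\ga(\beta-S)$ modulo $\pi$. So $\alpha-k\psi\in\pi\Z$ and $\phi\in\pi\Z+O(\ga)$. In case (ii) of Lemma \ref{lem:cut}, the integral $\int_\Gamma d\log\rho$ is $O(\log H)$ and lies in $2\pi i\Z+o(1)$. So $2i\phi\int_\Gamma d\log\rho\in\pi^2\Z+o(1)$, and \eqref{left} holds with $\kappa=0$.

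Now let $x\to+\infty$ with $N$ fixed. Then $f_j\to\pm\sin((j+1)\psi)/\sin\psi\ne0$, and $\log\rho$ becomes linear with slope $-\alpha/H$. The three integrals together contribute $\phi\alpha$. In the limit
\[
\log b=\log f_{k-1}+i(\psi+\alpha),\qquad\log(1+b)=\log f_k+i\alpha,
\]
and the same holds for $b^*$ with $i$ replaced by $-i$. Consider the algebraic variety of nonzero constants $(f_1,\dots,f_k,e^{i\psi},e^{i\alpha})$ that satisfy these relations, \eqref{Tsystem} for $j<k$ with $\mathsf e=1$, and $e^{2i\alpha}=e^{2ik\psi}$. On it $d\sum_w\mc R(w)=\alpha\,d\psi-\psi\,d\alpha$. So $\sum_w\mc R(w)-(\alpha-k\psi)\psi$ is locally constant. By the rule for changing logarithms it does not depend on the branches, and hence it takes finitely many values $c_2$. As $\alpha=H(\phi-\psi)$, we get
\[
\mc C=(\alpha-k\psi)\psi+\phi\alpha+c_2=H\phi^2-(H+k)\psi^2+c_2 .
\]
Compare this with \eqref{left} and put $\alpha'=2\pi(p+m)$. Then, modulo $\pi^2\Z$,
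\[
4\pi^2I+c_1-c_2+o(1)=H\Big(\psi+\frac{\alpha'}H\Big)^2-(H+k)\psi^2=\frac{\alpha'^2}{kg}-\frac{(\alpha'-k\psi)^2}k .
\]
The last term lies in $\frac{\pi^2}k\Z$.
\end{proof}

We call $\nu=I-p^2/(kg)$ the \emph{reduced energy} of an eigenvalue.

\begin{prop}\label{prop:rigid}
Fix $S$, a bound $\nu_0$, a small $\delta>0$ and a compact connected set $\mc K\subset\mc P$. For large $N$ and all parameters in $\mc K$, every reduced energy at most $\nu_0$ in the sector $S$ lies within $\delta$ of $\mc N$.
\end{prop}

\begin{proof}
For an arbitrary sequence $n_N$, let $\nu_N:\mc P\to[-\infty,\infty]$ be the $n_N$-th lowest reduced energy in the sector. These functions are continuous. Fix a point of $\mc P$. By Proposition \ref{prop:sumrule}, each real number outside a countable set is omitted by $\nu_N$, for all large $N$, on some connected neighbourhood of this point. So the $\nu_N$ are equicontinuous. Let $\nu_\infty$ be a locally uniform limit of a subsequence.

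Suppose that $\nu_\infty$ is finite at a point with $\ga>0$. Apply Proposition \ref{prop:sumrule} to the eigenvectors and to their spin reversals, obtaining integers $m,m'\ge0$. Then
\[
(m+m')(2p+m-m')\in kg(\mc N-\mc N).
\]
For each $\ga>0$ and all but countably many $\beta$ this forces $m=m'=0$. So $\nu_\infty$ takes values in $\mc N\cup\{\infty\}$ on a dense set, and hence everywhere. This proves the claim.
\end{proof}

For $\nu\in\mc N$ and large $N$, let $n_N(S,\nu)$ be the number of eigenvalues in the sector $S$ with reduced energy within $\delta$ of $\nu$. By Proposition \ref{prop:rigid} and continuity, this number is the same at all points of $\mc K$. We take $\mc K$ invariant under $\beta\mapsto-\beta$. Spin reversal then gives
\eq{\label{symmetry}
n_N(S,\nu)=n_N(-S,\nu).
}

\section{Demazure operators and the conformal spectrum}\label{sec:main}

Let $\mc V_j$, for $j\in\{0,\frac12,\dots,\frac k2\}$, be the integrable $\widehat{\mathfrak{sl}}_2$-module of level $k$ and spin $j$. Put $c=3k/(k+2)$ and $\Delta_S=S(S+1)/(k+2)$, so that the lowest eigenvalue of $L_0$ on $\mc V_j$ is $\Delta_j$. Let $\chi_j=\Tr_{\mc V_j}z^{2S^z}t^{L_0-c/24}$. We write monomials as
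\[
[S,I]=z^{2S}t^{I+\Delta_S-c/24}
\]
and call $I$ the \emph{degree}. Define linear maps by
\[
\partial_1\varphi(z)=\frac{z\varphi(z)-z^{-1}\varphi(z^{-1})}{z-z^{-1}},\qquad\varpi[S,I]=[\tfrac k2-S,I],\qquad\ind_j[S,I]=\sg_j(S)\,t^I .
\]
Then $\partial_1$ and $\partial_0=\varpi\partial_1\varpi$ are the Demazure operators at level $k$. Directly from the definitions, $\partial_1$ and $\varpi$ do not lower degrees, $\ind_j\partial_1=\ind_j$, and $\ind_j\varpi=\ind_{k/2-j}$.

\begin{lemma}\label{lem:Demazure}
For every finite sum $\varphi$ of monomials, $(\partial_1\partial_0)^n\varphi$ tends coefficientwise to $\sum_j\ind_j(\varphi)\chi_j$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By the Demazure character formula \cite{Ku02}, an alternating product of the operators $\partial_i$ applied to $[j,0]$ is the character of a Demazure submodule of $\mc V_j$. These submodules exhaust $\mc V_j$ as the length of the product grows. Since $\partial_i^2=\partial_i$ and $\ind_j\partial_i=\ind_j$, the lemma holds for these characters.

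Their span over the powers of $t$ is stable under $\partial_0$ and $\partial_1$, and contains $z^{2S}$ for $0\le S\le k/2$. For $S>0$, the polynomial $\partial_1z^{2S}$ is $z^{-2S}$ plus terms $z^{2S'}$ with $-S<S'\le S$. The operator $\partial_0$ acts in the same way with the reflection $S\mapsto k-S$. By induction the span contains all monomials.
\end{proof}

We can now state and prove the main result.

\begin{thrm}[Conformal spectrum]\label{thm:main}
Let $k\ge2$ and $(\ga,\beta)\in\mc P$, and put $g=1-k\ga/\pi$. Let $N\to\infty$ with fixed parity, and put $j=0$ for even $N$ and $j=k/2$ for odd $N$. For each $n$, the $n$-th lowest eigenvalue of $N(\mc H-E_*)/\pi^2$ converges to the $n$-th lowest eigenvalue of
\[
L_0-\frac c{24}+\frac{(gS^z+k\ga\beta/\pi)^2}{kg}-\frac{(S^z)^2}k\qquad\text{on }\mc V_j .
\]
Eigenvalues are counted with multiplicity. The same holds in each sector $S^z=S$.

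In particular \eqref{prediction} holds for the chain \eqref{TB}. With $\mathsf J(\alpha)=\int_0^\infty e^{-\alpha\omega}\tanh\frac\omega2\,d\omega$, the constants are
\[
\epsilon_\infty=\mathsf h_k-\sum_{l=1}^k\mathsf J(l),\qquad
\epsilon_{\rm s}=\frac k{k+1}-2\mathsf h_k+\tfrac12\mathsf J(\tfrac12)-\tfrac12\mathsf J(\tfrac{k+1}2).
\]
\end{thrm}

\begin{proof}
Choose $\mc K$ to contain $(\ga,\beta)$ and $(\ga_0,\pm\frac12)$. By Lemmas \ref{lem:fk} and \ref{lem:max} and continuity, eigenvalues with $I\le I_0$ have $I\ge-C$ and $|S|\le C$ throughout $\mc K$. So only finitely many pairs $(S,\nu)$ occur below a given scaled energy, and this finite set does not depend on $N$. It therefore suffices to prove that, for large $N$, the number $n_N(S,\nu)$ is the coefficient of $z^{2S}t^{\nu+S^2/k}$ in $\chi_{j_N}$.

We compute at the point $(\ga_0,-\frac12)$ of Section \ref{sec:SES}. There
\[
\frac{p^2}{kg}=\frac{S^2}k-\Delta_S+\frac c{24}.
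\]
So the degree of $z^{2S}t^{\nu+S^2/k}$ is the limiting scaled energy of the eigenvalues counted by $n_N(S,\nu)$. Fix $I_0$ and work modulo monomials of degree greater than $I_0$. Put
\[
\varphi_N=\sum_{S,\nu}n_N(S,\nu)\,z^{2S}t^{\nu+S^2/k},
\]
where the sum is over a large finite set of pairs that is invariant under $S\mapsto-S$.

By \eqref{symmetry} we have $\varphi_N=\partial_1\varphi_N$. Since $\partial_1[-S-1,I]=-\partial_1[S,I]$, the identity \eqref{recursion} says that $\partial_1\varphi_{N+1}\equiv\partial_1\varpi\varphi_N$ for large $N$. Here the change of scale from $N$ to $N+1$ is negligible. Consequently
\[
\varphi_{N+2n}\equiv(\partial_1\partial_0)^n\varphi_N .
\]
The identity \eqref{index} says that $\ind_{j'}(\varphi_N)\equiv\delta_{j',j_N}$. The monomials of $\varphi_N$ lie in a fixed finite set, so in Lemma \ref{lem:Demazure} a given coefficient stabilizes at a value of $n$ that does not depend on $N$. Hence each coefficient of degree at most $I_0$ in $\varphi_N$ eventually equals that in $\chi_{j_N}$. As $I_0$ is arbitrary, the first part follows.

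At $\ga=0$, the product of the permutation and $(R_k/r_k)(\lambda+i/2)$ acts on spin $J$ as $\prod_{l=J+1}^k(il-\lambda)/(il+\lambda)$ times the inverse of its value on spin $k$, up to the orientation of $\lambda$. Its logarithmic derivative gives the bond operator $2\sum_J(\mathsf h_J-\mathsf h_k)\mathsf P^J$, and differentiating \eqref{T:def} yields
\[
\mc H=\mc H_{\rm TB}-(N-2)\mathsf h_k-\frac k{k+1}.
\]
By Fourier transformation, a factor $u+i\alpha$ of $D_k^+$ contributes $-\frac12\mathsf J(\alpha)$ to $E_*$. This gives the stated constants.
\end{proof}

For $k=2$ we obtain $\epsilon_\infty=1$, $\epsilon_{\rm s}=\pi-5$ and $c=\frac32$. For every $k$ and large even $N$, the ground state of \eqref{TB} is a singlet and the first excitation is a triplet, with gap $(\pi^2+o(1))/N$.

\section{Discussion}

The analytic part of the proof only confines the reduced energies to a discrete set, and no dilogarithm is ever evaluated. The central charge and the multiplicities come from the two sequences of Verma modules and from the quantum trace at $\ga_0$.

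Theorem \ref{thm:main} concerns eigenvalues. It does not construct the currents as limits of lattice operators, and it gives no rate of convergence. Logarithmic corrections are expected at $\ga=0$ \cite{AGSZ89}. We have also not treated $\ga>\ga_0$.

The closed chain is not covered. Lemma \ref{lem:fk} has a direct analogue there, but Lemma \ref{lem:plateau} uses the values $f_j(i/2)=1$, which are special to double-row transfer matrices. For the closed chain one expects the constant solutions attached to all the modules $\mc V_j$ to occur, and some of these have $f_j=0$.

\appendix

\section{Polynomial eigenvalues of the Q-operator}\label{app:Q}

We prove Proposition \ref{prop:TQ}. Consider first the spin-$\frac12$ chain of \cite{VW20} with $n$ sites, arbitrary inhomogeneities and boundary parameters $\xi,\tilde\xi$. In our notation $z=e^{\ga(u-i/2)}$ and $\xi=q^{2a+1}$, and $\tilde\xi$ is the corresponding parameter of $\wt K$. Let $|q|<1$ and $|\xi\tilde\xi|<|q|^{2n}$. By \cite[Theorems 4.6, 5.1, 5.3 and Lemma 4.7]{VW20} there is an operator $\mc Q(z)$ with the following properties. It commutes with the transfer matrices $\mc T(z')$, and it is holomorphic apart from possible poles at $z^2\in q^{2\Z}\xi\cup q^{2\Z}\tilde\xi^{-1}$. At depth $M$ its expansion at $0$ begins with a nonzero scalar times $z^{2(n-M)}$. Finally,
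\eq{\label{VW}
(1-q^2z^4)\mc T(z)\mc Q(z)=p_+(z)\mc Q(qz)+p_-(z)\mc Q(z/q).
}
The polynomials $p_\pm$ have degree $4n+8$ and are symmetric in $\xi,\tilde\xi$, with $p_+(0)=\xi\tilde\xi$ and $p_-(0)=q^{2n}$. For $z^{-2n}\mc Q(z)$, relation \eqref{VW} is \eqref{TQ} for this chain. Polynomiality of $\mc Q$ is only conjectured in \cite{VW20}, so we prove what we need.

Take the parameters in general position, and let $v$ be a joint eigenvector of the $\mc T(z)$ at depth $M$. The scalar equation \eqref{VW} then has a unique Laurent series solution up to a factor. So $\mc Q(z)v=Q(z)v$ for a scalar function $Q$.

Transposition in the auxiliary space takes $\mathsf L(u)$ to $-\sigma^y\mathsf L(-u)\sigma^y$, and conjugation by $\sigma^y$ takes $K_1(u)$ to $\wt K_1(-u)$. Together with crossing symmetry \cite[Lemma 6.2]{VW20}, this shows that the reversed chain with $\xi$ and $\tilde\xi$ exchanged has the same spectrum. It has the same $p_\pm$, and hence the same $Q$. The two sets of possible poles are disjoint, so $Q$ is entire. By \eqref{VW}, $|Q(z/q)|\le C(|Q(z)|+|Q(qz)|)$ for large $z$. So $Q$ is a polynomial.

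By crossing symmetry and uniqueness, $z^{-2n}Q$ is even or odd in $u$. If it were odd, \eqref{TQ} at $u=0$ would make it vanish at $0$ and $i$, and hence at all positive multiples of $i$. So it is a polynomial of degree $M$ in $\cosh2\ga u$.

The existence of a nonzero solution of degree at most $M$ means that certain minors vanish. These are polynomials in the coefficients of the eigenvalue. They vanish on all joint eigenvalues exactly when they become nilpotent on substituting the coefficients of $\mc T$. This condition is algebraic in the parameters, so it holds for all their values.

Now take $n=kN$, $\xi=\tilde\xi$, and inhomogeneities that form $N$ strings of length $k$. The transfer matrix then preserves $V_k^{\otimes N}$ and restricts to $T_1$, up to a scalar factor common to all three terms of \eqref{VW} \cite{KR87,MN92}. So \eqref{TQ} has a nonzero solution of some degree $M'\le M$. Letting $u\to\infty$ gives
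\[
\cos\ga(kN-2M'+2a+1)=\cos\ga(kN-2M+2a+1).
\]
For generic $(\ga,\beta)$ this forces $M'=M$. The solution is therefore unique up to a factor. Since $Q^*$ is also a solution, we have $Q=Q^*$. \qed

\end{document}
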